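\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lem}{Lemma}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{defi}{Definition}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\N{\mathbb{N}}
\def\F{\mathcal{F}}
\def\Sph{\mathbb{S}^2}

\begin{document}
\begin{center}
{\LARGE\bf Increasing triangulations that converge to random spheres}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Starting from a tetrahedron, insert at each step a new vertex, either in a uniform face (with probability $1-p$) or on a uniform edge (with probability $p$), and join it to the vertices around it. For $p=0$ this gives a random stack-triangulation, whose distances are logarithmic and which has no Gromov--Hausdorff scaling limit. We prove that for every small enough $p>0$ there is an exponent $\alpha$, of order $p/\log(1/p)$, such that the triangulation after $n$ steps, with distances divided by $n^{\alpha}$, converges almost surely for the Gromov--Hausdorff--Prokhorov topology. The limit is homeomorphic to the $2$-sphere and has Hausdorff dimension $1/\alpha$.
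\end{abstract}

\section{Introduction}

There are two elementary ways to add a vertex to a triangulation of the sphere:
\begin{itemize}
\item[-] a \emph{face move} puts it inside a face and joins it to the three corners,
\item[-] an \emph{edge move} puts it in the middle of an edge and joins it to the two opposite vertices.
\end{itemize}
Fix $p\in[0,1]$ and let $M_0$ be the tetrahedron. To get $M_{n+1}$ from $M_n$, make an edge move on a uniform edge with probability $p$, and a face move in a uniform face otherwise. The two moves are the stellar subdivisions of topology, and we call $M_n$ the \emph{random stellar triangulation}.

For $p=0$ this is, up to the initial map, the growth model of stack-triangulations of Albenque and Marckert \cite{AM}. They proved that two random vertices are at distance about $(6/11)\log n$, so that no compact scaling limit exists. They also proved that uniform stack-triangulations converge to a tree. Neither law produces a surface. One may then ask whether a triangulation grown by local moves, made at uniformly chosen places, can converge to a random surface.

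We show that it can, and that an arbitrarily small proportion of edge moves is enough. The limits form a family of random spheres of unbounded dimension, none of which is the Brownian sphere. The proof requires $p$ to be smaller than a constant that we do not try to evaluate. We expect the same behavior for all $p\in(0,1]$, but we do not prove it.

\subsection{Contents}

Section \ref{comb} defines the model in continuous time. It also introduces the \emph{trace} left by a path on an earlier triangulation, and bounds the number of traces. Section \ref{top} recalls the topological notions that we need.

Section \ref{res} contains the main result, Theorem \ref{main}. For small $p>0$ it gives:
\begin{itemize}
\item[-] the almost sure convergence of $M_n$, with distances divided by an exact power $n^\alpha$,
\item[-] the topology of the limit, which is a sphere, and its Hausdorff dimension, which is $1/\alpha$.
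\end{itemize}
The two moves do not commute, the degrees are unbounded, and a path may cross an old edge at any of its subdivision points. We therefore have neither a monotone coupling nor a finite recursion for the distances, and the proof goes in two stages.

Section \ref{order} finds the order of the distances. Let $\rho\approx 3/(2p)$. We consider the probability that the two ends of an edge are joined by a short path. Below $0.4/\rho$ it decays with time, because a new route needs \emph{two} short edges. Above $1/(3\rho)$ it keeps typical distances small, because \emph{either} edge of a new route can be the short one. These two ranges overlap, and this gives tightness. Section \ref{ratio} then shows that geodesics meet any suitable pattern with positive frequency. It follows that all large distances grow at the same deterministic rate.

Section \ref{limit} studies the limit space. Two longer proofs are placed in the Appendix, Section \ref{ap}.

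\subsection{Literature about growing triangulations}

The case $p=0$ is also known as the random Apollonian network of Zhou, Yan and Wang \cite{ZYW}. Its diameter and the fluctuations of its distances were found by Ebrahimzadeh et al.\ \cite{E} and by Kolossv\'ary, Komj\'athy and V\'ag\'o \cite{KKV}. Da Silva et al.\ \cite{SB} simulated triangulations grown by various local moves. They observed small worlds for some rules and finite Hausdorff dimensions for others.

For trees, growth by uniform local moves is well understood. R\'emy's algorithm \cite{R} converges almost surely to the continuum random tree (see Curien and Haas \cite{CH}), and David et al.\ \cite{DD} studied vertex splitting rules whose dimension varies with the parameters. Caraceni and Stauffer \cite{CS} showed that uniform maps can be grown face by face. Their transition probabilities depend on the whole map and are designed to preserve the uniform law.

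\subsection{Literature about convergence of maps and of random metrics}

Uniform triangulations and quadrangulations converge to the Brownian sphere, by Le Gall \cite{LG} and Miermont \cite{Mi}. This space has dimension $4$, and Le Gall and Paulin \cite{LGP} identified its topology using Moore's theorem, as we do for our limits. See Stufler \cite{St} for recent extensions. These results rest on enumeration, which is not available for $M_n$.

Closer to our setting, Khristoforov, Kleptsyn and Triestino \cite{KKT} constructed self-similar random metrics on hierarchical graphs and on the Sierpi\'nski gasket. Limits of substitution graphs are also studied by Neroli \cite{N}. In those spaces cells meet at finitely many points, so distances obey a finite recursion and the limit is not a surface.

On surfaces, the Liouville quantum gravity metric was obtained by proving tightness (Ding, Dub\'edat, Dunlap and Falconet \cite{DDDF}) and then uniqueness (Gwynne and Miller \cite{GM}). We follow this plan, and we take from \cite{GM} the idea of improving the best Lipschitz constants between two metrics. The principle that geodesics meet a given pattern with positive frequency goes back to van den Berg and Kesten \cite{BK}. The Gaussian and conformal tools of \cite{DDDF,GM} have no counterpart here.

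\section{Stellar triangulations}\label{comb}

\subsection{Triangulations and moves}

A \emph{triangulation} is a simplicial complex drawn on the sphere $\Sph$ and covering it. Edges and faces are open sets, unless they are said to be closed. The \emph{skeleton} is the union of the closed edges, and $V(T)$ is the set of vertices of $T$. The \emph{diamond} of an edge is the union of this edge and its two faces. A \emph{subdivision} of $T$ is a triangulation obtained from $T$ by finitely many moves.

A move never creates an edge between two old vertices. Any two neighbors of the new vertex were at distance at most $2$ before the move. Hence \emph{moves do not decrease the distances between old vertices}.

\subsection{The growth in continuous time}\label{cont}

Define $\rho$ and $\beta$ by $\beta=2\rho+3=3/p$. Let $(T_t)_{t\ge0}$ be the process, started from the tetrahedron, in which each face undergoes a face move at rate $\rho$ and each edge is split by an edge move at rate $1$. After $n$ moves there are $2n+4$ faces and $3n+6$ edges, so the total rate is $\beta(n+2)$. Thus we may write $T_t=M_{N_t}$, where $N_t+2$ is a Yule process, and
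\begin{equation}\label{yule}
e^{-\beta t}N_t\longrightarrow W\in(0,\infty)\quad\text{a.s.}
\end{equation}
Let $(\F_t)$ be the filtration of the process and $d_t$ the graph distance in $T_t$. An edge \emph{survives} as long as it is not split.

Given $\F_s$, the evolution inside a closed face or a closed diamond of $T_s$ is a copy of a fixed process. Sets of faces with no face and no side in common evolve independently. After time $u$, the number of sub-edges of an edge is geometric with mean $e^u$. The number of faces inside a given face has an exponential tail, and its product with $e^{-\beta u}$ is a martingale bounded in $L^2$.

An \emph{element} of $T_s$ is a face or an edge. Its \emph{zone} consists of this face, or of the two faces of this edge, together with the faces that share a side with them. An event or a variable attached to an element is \emph{local} if it depends only on $\F_s$ and on the later evolution in the zone. The dual graph has degree $3$. Hence the elements can be colored with $\chi$ colors, where $\chi$ is an absolute constant, so that zones of the same color have no face or side in common. Local variables of the same color are independent given $\F_s$. By H\"older's inequality, local variables $Y_a\ge0$ attached to distinct elements satisfy
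\begin{equation}\label{holder}
\E\Big(\prod_aY_a\,\Big|\,\F_s\Big)\le\prod_a\E(Y_a^\chi\mid\F_s)^{1/\chi}.
\end{equation}

Until Proposition \ref{expo}, the letters $c,C$ denote positive absolute constants, and $\rho$ is always assumed large enough.

\subsection{Combinatorial facts}

\subsubsection{Traces}

A \emph{path} is a self-avoiding path in some subdivision of the triangulation $T$ under consideration, seen as a curve on the sphere. Its length is its number of edges.

\begin{defi}
A \emph{crossing} of a face $f$ is a path whose ends lie on $\partial f$, but not on a common closed side, and which otherwise lies in $f$. A \emph{bridge} of an edge $AB$ is a path from $A$ to $B$ which otherwise lies in the diamond of $AB$. A path \emph{uses} an element if it contains a crossing or a bridge of this element.

The \emph{sites} of $T$ are its vertices and edges. The \emph{trace} of a path in $T$ consists of the set of sites that it meets, the set of elements that it uses, and the two simplices that contain its ends. We let $n$ be the number of elements used, and we call
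\[\kappa=2\,\#\{\text{vertices met}\}+\#\{\text{edges met}\}\]
the \emph{weight} of the trace. For $T=T_s$ we write $n_s(\gamma)$ and $\kappa_s(\gamma)$.
\end{defi}

A face $f$ of $T_s$ is \emph{filled} at time $s'$ if every face of $T_{s'}$ in $f$ lies in a face created by a face move after time $s$. The faces that fail this condition form a branching process with birth rate $3$ and death rate $\rho$. Therefore
\begin{equation}\label{fill}
\P(f\text{ is not filled at time }s'\mid\F_s)\le e^{-(\rho-3)(s'-s)}.
\end{equation}

\begin{lem}\label{trace}
$(i)$ In a path, crossings and bridges of distinct elements are edge-disjoint. Moreover $n\le2\kappa$ and $\kappa\le 9n+4$.

$(ii)$ We have $n\ge1$ if the path joins two disjoint closed simplices of $T$, or if it contains a crossing or a bridge of a triangulation of which $T$ is a subdivision.

$(iii)$ Suppose that the ends of the path are distinct vertices $x,y$ of $T$. Then $d_T(x,y)\le\kappa$, and every site met lies in the closure of a used element. If no face is used, the path is a concatenation of bridges.

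$(iv)$ Let $s\le s'$, let $\gamma$ be a path in a subdivision of $T_{s'}$, and set $\Delta=\kappa_{s'}(\gamma)-\kappa_s(\gamma)$. Then $\Delta\ge0$. At most $4\Delta$ elements of $T_s$ used by $\gamma$ are faces filled at time $s'$ or edges split by time $s'$. If $\Delta=0$, the bridges of $T_s$ contained in $\gamma$ are bridges of $T_{s'}$.
\end{lem}

\begin{proof}
List the sites in the order in which they are met, without immediate repetitions. Between two consecutive sites, the path either crosses a face, or joins two points of a closed edge $e=AB$ inside the diamond of $e$. In the second case the two sites are $A$ and $B$, or $e$ and one of its ends. The bridges correspond to the blocks $A,B$ and $A,e,B$ of the list. This gives the disjointness in $(i)$.

It also shows that if $n\ge1$, every site of the list lies in the closure of a used element, except perhaps an edge in first or last position. If $n=0$, the list is a block of consecutive terms of some $e,x,e'$, where $x$ is an end of $e$ and of $e'$. The second remark gives $(ii)$. The closure of an element has weight at most $9$, so $\kappa\le9n+4$. Every used face has a side that is met, and there are at most as many bridges as vertices met, so $n\le 2\kappa$. Since consecutive sites lie on a common closed face, $(iii)$ follows as well.

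For $(iv)$, an edge of $T_s$ met by $\gamma$, on which $\gamma$ meets $k$ vertices of $T_{s'}$, contributes at least $\max(1,2k)\ge1+k$ to $\kappa_{s'}$. So $\Delta$ is at least the number of new vertices met on edges of $T_s$, plus the number of faces of $T_s$ in which $\gamma$ meets a site of $T_{s'}$. Consider a crossing of $f$ that meets no new vertex and no new site in $f$. After an edge move it is still a crossing of a face, and no face move can occur in the face that it crosses. Hence $f$ is not filled. Likewise, a bridge of $e$ that meets no new vertex on $e$, and no new site in the two faces of $e$, remains a bridge of $e$, and $e$ survives. Each new vertex or face counted above is relevant to at most four elements.
\end{proof}

\subsubsection{Ripe edges}

An edge $e$ of $T_s$ is \emph{ripe} on $[s,s']$ if it survives until $s'$ and if, on each of its two sides, two consecutive modifications of the face adjacent to $e$ during $[s,s']$ are face moves. While $e$ survives, this face is modified by face moves at rate $\rho$ and by edge moves at rate $2$. Hence
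\begin{equation}\label{ripe}
\P(e\text{ is not ripe on }[s,s']\mid \F_s,\ e\text{ survives until }s')\le Ce^{-c\rho(s'-s)}.
\end{equation}

\begin{lem}\label{indep}
If $e$ is ripe on $[s,s']$, its diamond in $T_{s'}$ has no face or side in common with the diamond of any other edge of $T_{s'}$ contained in the skeleton of $T_s$.
\end{lem}

\begin{proof}
Let $e=AB$, and let $O_1,O_2$ be the vertices inserted by the two moves on one side. The face adjacent to $e$ at time $s'$ lies in the triangle $ABO_2$. This face and its two neighbors on the same side of $e$ therefore lie in $ABO_1$. The closure of $ABO_1$ meets the skeleton of $T_s$ only along the closed edge $e$.
\end{proof}

\subsubsection{Counting traces}

Fix a trace $\tau_0$ in $T_0$. The number of choices for $\tau_0$ is bounded by an absolute constant. Consider all paths, in all subdivisions of $T_s$, whose trace in $T_0$ is $\tau_0$. Let $\mathcal T_s$ be the set of their traces in $T_s$, and put
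\[\theta_s=\frac1{C_0(1+\rho\min(s,1))},\qquad \Sigma_s=\sum_{\tau\in\mathcal T_s}\theta_s^{\kappa(\tau)}.\]

\begin{lem}\label{count}
For a suitable absolute constant $C_0$, we have $\E\Sigma_s\le e^{C_0\rho s}$. If $\tau_0$ is the trace of a crossing or of a bridge, then $\E\Sigma_s\le 2e^{-s/2}$.
\end{lem}

The proof is in Section \ref{apcount}. This lemma permits a Peierls argument in spite of the unbounded degrees.

\begin{lem}\label{peierls}
Declare each element of $T_s$ \emph{bad} on a local event of probability at most $w$ given $\F_s$. Let $\varepsilon\in(0,1)$ and $n_0\ge1$, and assume that $q=2\theta_s^{-13}w^{\varepsilon/\chi}\le1$. The probability that some trace of $\mathcal T_s$ uses $n\ge n_0$ elements, more than $\varepsilon n$ of which are bad, is at most $q^{n_0}\,\E\Sigma_s$.
\end{lem}

\begin{proof}
Such a trace uses at least $\varepsilon n/\chi$ bad elements of one color. Given $\F_s$, this has probability at most $2^nw^{\varepsilon n/\chi}=q^n\theta_s^{13n}\le q^{n_0}\theta_s^\kappa$.
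\end{proof}

\section{Topologies}\label{top}

The Gromov--Hausdorff--Prokhorov distance compares two compact metric spaces endowed with probability measures. It is the infimum, over all isometric embeddings in a common space, of the maximum of the Hausdorff distance between the images and the Prokhorov distance between the measures. We only need the following criterion. Let $V_t$ be finite subsets of a compact space $(S,D)$, each endowed with a metric $D_t$. Suppose that $V_t\to S$ for the Hausdorff distance, that $\max_{V_t\times V_t}|D_t-D|\to0$, and that the uniform measure on $V_t$ converges weakly to $\mu$. Then $(V_t,D_t)$, with its uniform measure, converges to $(S,D,\mu)$.

To recognize the sphere we use Moore's theorem \cite{Mo}. \emph{Let $\Pi$ be a continuous surjection from $\Sph$ onto a metric space $S$ with more than one point. If every fiber of $\Pi$ is connected and has a connected complement, then $S$ is homeomorphic to $\Sph$.}

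\section{Asymptotic behavior of stellar triangulations}\label{res}

Let $\mu_n$ be the uniform measure on $V(M_n)$.

\begin{theo}\label{main}
There are absolute constants $p_0,c,C>0$ with the following property. For every $p\in(0,p_0)$ there is a deterministic exponent $\alpha$ satisfying
\[\frac{cp}{\log(1/p)}\le\alpha\le\frac{Cp}{\log(1/p)},\]
and a random compact measured metric space $(S,D_S,\mu)$, such that
\[\big(V(M_n),\,n^{-\alpha}d_{M_n},\,\mu_n\big)\xrightarrow[n\to\infty]{a.s.}(S,D_S,\mu)\]
for the Gromov--Hausdorff--Prokhorov topology. Almost surely, $S$ is homeomorphic to $\Sph$ and has Hausdorff dimension $1/\alpha$.
\end{theo}

The convergence is proved in this section, and the last sentence in Section \ref{limit}.

\subsection{The order of the distances}\label{order}

We fix the following parameters, of which the first three are absolute:
\[\omega=150\chi,\quad K=300\chi\omega,\quad \eta=\frac1{10K},\quad h=\rho^{-1+\eta},\quad h'=\rho^{-1+\eta/2},\quad\Lambda=C_1\log\rho.\]
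Here $C_1$ is a large absolute constant. We also fix a small absolute constant $\delta>0$. A probability is \emph{negligible} if it is at most $C\rho^{-4\omega}$. Lemma \ref{peierls} will mostly be used in two cases:
\begin{itemize}
\item[(A)] $s\le2h$, $w\le\rho^{-1/2}$ and $\varepsilon=1/2$. Then $\theta_s^{-1}\le C\rho^\eta$ and $q\le\rho^{-1/(8\chi)}$.
\item[(B)] $s$ is arbitrary, $w\le\rho^{-\omega}$ and $\varepsilon=1/10$. Then $q\le1/\rho$.
\end{itemize}

The \emph{length at time $t$} of an element of $T_s$ is the least length of a bridge, or of a crossing, of this element in $T_t$. It is a local variable. Let $X_u$ be the length at time $u$ of an edge of $T_0$, and $Z_u\in\N\cup\{\infty\}$ that of a face of $T_0$. Set
\[F_u(r)=\P(X_u\le r),\qquad G_u(r)=\P(Z_u\le r),\qquad w_u(r)=\max(F_u(r),G_u(r)).\]
The diamond of an edge can only shrink while the edge survives, so
\begin{equation}\label{wait}
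F_{u+s}(r)\ge e^{-s}F_u(r).
\end{equation}

\subsubsection{Lower bounds}

Let $f$ be a face of $T_0$, and suppose that its side $e=AB$ survives until time $h$. A \emph{collar path} is a path in the closure of $f$ which avoids $A$ and $B$, and joins the closed face of $T_h$ adjacent to $e$ to one of the two other closed sides of $f$.

\begin{lem}\label{collar}
Assume that $w_u(r)\le\rho^{-1/2}$. The probability that $e$ survives until $h$ and that $T_{u+h}$ contains a collar path of length at most $\rho^{\eta/2}r$ is negligible. Moreover $G_{u+h}(\rho^{\eta/2}r)\le\rho^{-1/2}$.
\end{lem}

\begin{proof}
If $e$ survives then, up to a negligible probability, at least $\rho^\eta/2$ face moves occur before time $h$ in the face adjacent to $e$ inside $f$. Call the inserted vertices $O_i$. The arcs $AO_iB$ are disjoint apart from their ends, and a collar path $\gamma$ meets all of them. So $\kappa_h(\gamma)\ge\rho^\eta/2$ and $n_h(\gamma)\ge\rho^\eta/20$.

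Call bad the elements of $T_h$ of length at most $r$ at time $u+h$. By (A), except with probability $Ce^{C_0\rho^\eta}\rho^{-\rho^\eta/(160\chi)}$, at most half of the elements used by any such $\gamma$ are bad. Then $\gamma$ is longer than $\rho^\eta r/40$.

A crossing of $f$ has an end on some open side, and it is a collar path if this side survives until $h$. The probability that some side is split before $h$ is at most $3h$. This gives the last claim.
\end{proof}

In the next lemma the value of the constant $2.1$ matters.

\begin{lem}\label{step}
Assume that $u\ge h$, that $F_u(r)\le1/\rho$, and that $w_v(r)\le\rho^{-1/2}$ for $v\in[u-h,u]$. Then
\[F_{u+h}(r)\le e^{-h}F_u(r)+2.1\,\rho h\,F_u(r)^2+\rho^{-3\omega},\qquad G_{u+h}(r)\le\rho^{1/4}F_u(r)+\rho^{-3\omega}.\]
\end{lem}

\begin{proof}
Lengths are taken at time $u+h$, and \emph{short} means of length at most $r$. Let $s_i=h+ih'$ for $0\le i\le K$, so that $s_K\le2h$. By \eqref{wait}, an edge of $T_{s_i}$ is short with conditional probability at most $\phi=e^hF_u(r)$.

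Let $\gamma$ be a short bridge of a given edge $e=AB$ of $T_0$, or a short crossing of a given face. All the elements that it uses are short. By (A) with $n_0=(K-4)/9$, the existence of such a path with $\kappa_{s_K}(\gamma)\ge K$ has negligible probability.

By Lemma \ref{count}, the expected number of possible traces of $\gamma$ in $T_{s_i}$ with weight less than $K$ is at most $C(C\rho^\eta)^K\le\rho^{1/5}$. Apply \eqref{fill} and \eqref{ripe} to the elements used by these traces. Up to a negligible probability, for each $i<K$, all these faces are filled at time $s_{i+1}$, and all those of these edges that survive until $s_{i+1}$ are ripe on $[s_i,s_{i+1}]$.

Outside these negligible events, there is an $i<K$ with $\kappa_{s_i}(\gamma)=\kappa_{s_{i+1}}(\gamma)<K$. By Lemma \ref{trace}$(iv)$, $\gamma$ then uses no face of $T_{s_i}$. The edges that it uses are ripe on $[s_i,s_{i+1}]$ and are short as edges of $T_{s_{i+1}}$. By Lemma \ref{indep}, $k$ given ripe edges are all short with probability at most $\phi^k$, given $\F_{s_{i+1}}$.

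If $\gamma$ is a crossing, it uses at least one edge. This has probability at most $K\rho^{1/5}\phi$, which proves the bound on $G$.

If $\gamma$ is a bridge, it is a concatenation of $k$ bridges of $T_{s_{i+1}}$. If $k=1$, then $e$ survives until $h$ and is short as an edge of $T_h$. This has probability $e^{-h}F_u(r)$. The case $k\ge3$ has probability at most $K\rho^{1/5}\phi^3$, which is $o(\rho h\phi^2)$.

If $k=2$, the two edges are $AO$ and $OB$ for some vertex $O$. For a given $O$, let $i(O)$ be the first $i$ such that both edges exist at time $s_i$ and are ripe on $[s_i,s_{i+1}]$. Since diamonds shrink, both are short as edges of $T_{s_{i(O)+1}}$. So this case has probability at most $\phi^2\,\E Y_{s_K}$. Here $Y_s$ counts the vertices of the closed diamond of $e$ in $T_0$ that have been adjacent to both $A$ and $B$ at some time up to $s$.

Such a vertex is adjacent to $A$ and $B$ from its creation. It is created by a face move in a face of $AB$, by an edge move on one of the five sides of these faces, or by an edge move on an edge whose two opposite vertices are $A$ and $B$. Edges of the last kind join two common neighbors of $A$ and $B$ that are consecutive around $A$, so there are at most $Y_s$ of them. Thus $Y_0=2$ and $Y$ increases at rate at most $2\rho+5+Y_s$. Hence $\E Y_{s_K}\le(2+(2\rho+5)s_K)e^{s_K}=(2+o(1))\rho h$.
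\end{proof}

\begin{lem}\label{decay}
Assume either that $r<1$, or that $u\ge2h$, $F_u(r)\le1/(3\rho)$ and $G_v(r)\le\rho^{-1/2}$ for all $v\in[u-2h,u]$. Then
\[w_v(r)\le\rho^{-1/2}\ \text{ for }v\ge u,\qquad F_v(r)\le1/(3\rho)\ \text{ for }v\ge u+\delta,\]
\[w_v(2r)\le\rho^{-\omega}e^{-(v-u-\Lambda)/2}\ \text{ for }v\ge u+\Lambda.\]
\end{lem}

\begin{proof}
Suppose first that $r\ge1$. By \eqref{wait}, $F_v(r)\le e^{2h}/(3\rho)\le0.4/\rho$ on $[u-2h,u]$. When $F_v(r)\le0.4/\rho$, the first bound of Lemma \ref{step} gives
\[F_{v+h}(r)\le(1-h/10)F_v(r)+\rho^{-3\omega}.\]
By induction on intervals of length $h$, Lemma \ref{step} applies at all times $v\ge u-h$. For $v\ge u$ we get $G_v(r)\le\rho^{-1/2}$ and
\[F_v(r)\le e^{h-(v-u)/10}/(3\rho)+\rho^{-2\omega}.\]
This proves the first two claims. With the second bound of Lemma \ref{step}, it also gives $w_{u+\Lambda/2}(r)\le\rho^{-\omega}$. If $r<1$ these three statements are trivial.

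Now let $s=v-u-\Lambda/2$, and call bad the elements of $T_s$ of length at most $r$ at time $v$. Consider the traces in $T_s$ of the bridges or crossings of a given element of $T_0$. By Lemma \ref{count}, one of them has $n\le3$ with probability at most $C\rho^{31}e^{-s/2}$. By (B), one of them has more than $n/10$ bad elements with probability at most $Ce^{-s/2}$. Outside these events the element has length greater than $2r$. The claim follows if $C_1$ is large.
\end{proof}

\subsubsection{Upper bounds}

Let $e=AB$ be an edge of $T_0$ that survives until time $\delta$. A \emph{detour} of $e$ is a path $AOB$ such that $O$ was inserted before time $\delta-h$ by a face move in a face of $e$, and both $AO$ and $OB$ are ripe on $[\delta-h,\delta]$. The number of these insertions is Poisson with mean $2\rho(\delta-h)$. Each new edge survives until $\delta$, independently, with probability at least $e^{-\delta}$. With \eqref{ripe}, this gives
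\begin{equation}\label{detours}
\P(e\text{ survives until $\delta$ and has at least }1.9\,\rho\delta\text{ detours})\longrightarrow e^{-\delta}\quad\text{as }\rho\to\infty.
\end{equation}
By Lemma \ref{indep}, given $\F_\delta$, the lengths of $e$ and of all the edges of its detours, seen as edges of $T_\delta$, are independent. Bridges of $AO$ and $OB$ in $T_\delta$ form together a bridge of $e$ in $T_0$.

\begin{lem}\label{upper}
Let $g=1/100$ and $r\le m$. If $F_u(r)\ge1/(3\rho)$ and $F_u(m)\ge g$, then $F_{u+\delta}(m+r)\ge g$.
\end{lem}

\begin{proof}
At time $u+\delta$, a given detour has one edge of length at most $r$ and the other of length at most $m$ with probability
\[2F_u(r)F_u(m)-F_u(r)^2\ge\frac{2g}{3\rho}-\frac1{9\rho^2}\ge\frac{0.66\,g}{\rho}.\]
The edge $e$ of $T_\delta$ itself has length at most $m$ with probability at least $g$. On the event in \eqref{detours}, the conditional probability that $X_{u+\delta}\le m+r$ is thus at least
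\[g+(1-g)(1-e^{-1.25\,g\delta})\ge g(1+1.2\,\delta).\]
We conclude since $e^{-\delta}(1+1.2\,\delta)>1$.
\end{proof}

\subsubsection{The scale and the exponent}

\begin{pro}\label{scale}
There is a non-decreasing function $R:[0,\infty)\to[1,\infty)$ such that, for all $u\ge0$:

$(i)$ $R(u+2\Lambda)\ge2R(u)$ and $R(u+\delta)\le C\Lambda R(u)$,

$(ii)$ $w_u(R(u)/2)\le\rho^{-1/2}$, and $w_v(R(u))\le\rho^{-\omega}e^{-(v-u-\Lambda)/2}$ for $v\ge u+\Lambda$,

$(iii)$ $\E\exp\big(X_u/(C\Lambda R(u))\big)\le C$.
\end{pro}

\begin{proof}
Let $r_j$ be the least integer with $F_{j\delta}(r_j)>1/(3\rho)$, and $m_j$ the least integer with $F_{j\delta}(m_j)\ge g$. We have $r_0=m_0=1$. By Lemma \ref{upper} and \eqref{wait},
\[m_{j+1}\le m_j+r_j,\qquad r_{j+1}\le m_j.\]
We show by induction that Lemma \ref{decay} applies to $(u,r)=(j\delta,r_j-1/2)$. This is clear for $j=0$. Assume it up to $j$. For $i\le j$, the lemma gives $r_{i'}\ge r_i$ if $i'\ge i$, and $r_{i'}\ge2r_i$ if $(i'-i)\delta\ge\Lambda$. Hence
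\[r_{j+1}\le m_j\le1+\sum_{i<j}r_i\le C\Lambda r_j\le\rho^{\eta/2}(r_j-1/2).\]
By Lemma \ref{collar}, $G_v(r_{j+1})\le\rho^{-1/2}$ for all $v\ge j\delta+h$. This completes the induction. With $R(u)=r_{\lfloor u/\delta\rfloor}$, we have proved $(i)$ and $(ii)$. By \eqref{wait}, the number $M=C\Lambda R(u)$ also satisfies $F_v(M)\ge g/2$ for all $v\le u$.

To prove $(iii)$ we build a bridge of an edge $e$ of $T_0$, all lengths being taken at time $u$. Let $u_0<u_1<\dots<u_k=u$ be spaced by $\delta$, with $0\le u_0<\delta$. At time $u_0$ all the sub-edges of $e$ are \emph{pending}. An edge pending at time $u_i<u$ is \emph{resolved} if it survives until $u_{i+1}$ and, during this step, acquires a detour whose two edges have length at most $M$. Otherwise its sub-edges are pending at time $u_{i+1}$. If $U_i$ is the number of edges pending at time $u_i$, then $X_u\le2M\sum_iU_i$.

By Lemma \ref{indep}, the lengths examined in one step are independent of the future of the diamonds of the edges that remain pending. So we may condition on all that precedes step $i$, and write $U_{i+1}$ as a sum of $U_i$ local variables $\xi$. By \eqref{detours}, $\P(\xi\ge1)\le2\delta$. The geometric law of the number of sub-edges gives $\P(\xi\ge l)\le\delta^{l-1}$. Hence $\E e^{2\chi\xi}\le e$ if $\delta$ is small. By \eqref{holder}, the conditional mean of $e^{2U_{i+1}}$ is at most $e^{U_i}$. Thus $\exp(U_0+\dots+U_{i-1}+2U_i)$ is a supermartingale, and $\E\exp(\sum_i U_i)\le\E e^{2U_0}\le C$.
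\end{proof}

From now on $\rho$ is fixed, and $c,C$ may depend on $\rho$ unless otherwise stated.

\begin{pro}\label{expo}
There is $\lambda\in(0,1]$ such that $\lambda\log\rho$ lies between two positive absolute constants and, for all $u\ge0$ and $x>0$,
\begin{equation}\label{tails}
\E\exp(ce^{-\lambda u}X_u)\le C,\qquad w_u(xe^{\lambda u})\le C\sqrt x.
\end{equation}
\end{pro}

\begin{proof}
Let $a_u=\E X_u$. Then $1\le a_u\le e^u$, and $cR(u)\le a_u\le CR(u)$ by Proposition \ref{scale}. Take a shortest bridge in $T_s$ and replace each of its edges by a bridge in $T_{s+u}$. This shows that $a_{s+u}\le a_sa_u$.

Conversely, let $AB$ be an edge of $T_0$. A path from $A$ to $B$ uses one of the ten elements of $T_0$, so $d_s(A,B)\ge R(s)/2$ with probability at least $1-10\rho^{-1/2}$. By Lemma \ref{trace}, every bridge of $AB$ then uses at least $R(s)/26$ elements of $T_s$. By $(i)$ and $(ii)$ of Proposition \ref{scale}, $w_u(cR(u))\le\rho^{-\omega}$ for some $c$. So (B) shows that $X_{s+u}\ge cR(s)R(u)$ with probability at least $1/2$. Hence $a_{s+u}\ge ca_sa_u$.

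By Fekete's lemma, $e^{\lambda u}\le a_u\le Ce^{\lambda u}$ for some $\lambda\le1$. Proposition \ref{scale} now gives $\lambda\ge(\log2)/(2\Lambda)$, the first bound in \eqref{tails}, and $w_u(xe^{\lambda u})\le Cx^{1/(2\lambda)}$. The last inequality implies the second bound in \eqref{tails}.

Finally, let $s=\frac14\log\rho$. If $F_u(m)\ge g$, then $F_{u+s}(m)\ge g\rho^{-1/4}$ by \eqref{wait}, and hence $F_{u+s+\delta}(2m)\ge g$ by \eqref{detours}. Iterating and comparing with \eqref{tails} gives $\lambda\le(\log2)/s$.
\end{proof}

Say that an event holds \emph{with overwhelming probability} (w.o.p.) if its probability is at least $1-Ce^{-t}$, uniformly in the parameters other than $t$.

\begin{lem}\label{apriori}
For $0\le s\le t$, the following hold w.o.p.

$(a)$ For all $x,y\in V(T_s)$, $d_t(x,y)\le Ce^{\lambda(t-s)}(d_s(x,y)+t^2)$.

$(b)$ Every path $\gamma$ in $T_t$ has length at least $ce^{\lambda(t-s)}(\kappa_s(\gamma)-Ct^2)$.

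$(c)$ The vertices of $T_t$ in any closed face of $T_s$ are at mutual distances at most $Ct^2e^{\lambda(t-s)}$.
\end{lem}

\begin{proof}
For $(a)$, replace each edge of a geodesic of $T_s$ by a shortest bridge. By \eqref{holder} and \eqref{tails}, the bound fails for a given pair with conditional probability at most $e^{-t^2}$. The expected number of pairs is at most $Ce^{2\beta t}$.

For $(b)$, apply (B) with $n_0=t^2$, the bad elements being those of length at most $ce^{\lambda(t-s)}$.

For $(c)$, note that w.o.p., for all integers $0\le i\le t-s$, each face of $T_{s+i}$ contains at most $t^2$ faces of $T_{s+i+1}$. Follow a sequence of nested faces containing a given vertex, and apply $(a)$ to the corners of consecutive faces. The bounds form a geometric series.
\end{proof}

\subsection{All distances grow at the same rate}\label{ratio}

By \eqref{tails} we may fix $C_2$ such that $\P(X_{u'}>C_2e^{\lambda u})\le1/20$ whenever $u'\le u+1$.

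\begin{pro}\label{geo}
There are constants $L,H\ge1$ and $c>0$ with the following property. Let $v\ge H$ and $\ell=C_2e^{\lambda(v-H)}$. Let $\mathcal B$ be an event concerning the evolution of a closed diamond. Assume that $\mathcal B$ implies that the central edge survives until time $H$ and that $X_v\le\ell$. Assume also that $\mathcal B$ has probability at least $1/4$ given this survival.

Then for $t\ge v+L$, w.o.p., any two vertices $x,y$ of $T_{t-v-L}$ are joined by a geodesic of $T_t$ which uses at least
\[ce^{-\lambda v}d_t(x,y)-t^3\]
edges of $T_{t-v}$ whose diamonds realize $\mathcal B$.
\end{pro}

The proof is in Section \ref{apgeo}.

\begin{pro}\label{rate}
Let $\zeta\in(0,1]$. Almost surely, for all large $t\in\zeta\N$ and all $x,y\in V(T_t)$,
\[\big|d_{t+\zeta}(x,y)-e^{\lambda\zeta}d_t(x,y)\big|\le Ct^{-3}d_t(x,y)+e^{C\log^2t}.\]
\end{pro}

\begin{proof}
Let $v\ge H$, and condition an edge to survive until time $H$. By the choice of $C_2$ and by \eqref{tails}, with conditional probability at least $4/5$,
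\[X_v\text{ and }X_{v+\zeta}\text{ both lie in }[c_1e^{\lambda v},\,C_2e^{\lambda(v-H)}],\]
where $c_1>0$ does not depend on $v$. For $m>0$, split this event, survival included, into
\[\mathcal B^-:\ X_{v+\zeta}\le mX_v\qquad\text{and}\qquad\mathcal B^+:\ X_{v+\zeta}>mX_v.\]
One of the two has conditional probability at least $1/4$. It satisfies the assumptions of Proposition \ref{geo} both for $v$ and for $v+\zeta$.

Let $\Theta$ be large and $t\in[\Theta,4\Theta]$. Write $d=d_t$ and $d'=d_{t+\zeta}$. Set $v_k=H+10k\lambda^{-1}\log\Theta$ and $E_k=\Theta^6e^{\lambda v_k}$. We construct deterministic nested intervals $[a_k,b_k]$, which depend on $\Theta$ but not on $t$, such that
\begin{equation}\label{Hk}
a_kd-E_k\le d'\le b_kd+E_k\quad\text{on }V(T_t)\times V(T_t)
\end{equation}
with probability at least $1-C(k+1)e^{-t}$. By monotonicity and Lemma \ref{apriori}$(a)$, we can take $a_0=1$ and $b_0=C$.

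Suppose that \eqref{Hk} holds with $[a_k,b_k]=[a,b]$ and $b-a\ge\Theta^{-3}$. Take $m=(a+b)/2$ and $v=v_{k+1}$, so that $E_k=\Theta^{-4}e^{\lambda v}$. Let $x,y\in V(T_{t-v-L})$.

\emph{First case: $\mathcal B^-$ has conditional probability at least $1/4$.} Take the $d$-geodesic given by Proposition \ref{geo}. It contains $N\ge ce^{-\lambda v}d(x,y)-t^3$ bridges of edges that realize $\mathcal B^-$. Each has length at least $c_1e^{\lambda v}$, and the $d'$-distance between its ends is at most $m$ times this length. Apply \eqref{Hk} to the $N+1$ remaining geodesic segments. We get
\begin{align*}
d'(x,y)&\le b\,d(x,y)-N\big((b-m)c_1e^{\lambda v}-E_k\big)+E_k\\
&\le\big(b-c(b-a)\big)d(x,y)+Ct^3e^{\lambda v}.
\end{align*}

\emph{Second case: $\mathcal B^+$ has conditional probability at least $1/4$.} Take the $d'$-geodesic given by Proposition \ref{geo}, applied with $t+\zeta$ and $v+\zeta$. The $d$-distance between the ends of each of its $N$ bridges is at most $1/m$ times the length of this bridge. So
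\begin{align*}
a\,d(x,y)&\le d'(x,y)-N\big((1-a/m)c_1e^{\lambda v}-E_k\big)+E_k\\
&\le d'(x,y)-c(b-a)d(x,y)+Ct^3e^{\lambda v}.
\end{align*}

By Lemma \ref{apriori}$(c)$, either bound extends to all $x,y\in V(T_t)$ with an additional error $Ct^2e^{\lambda v}$. The total error is less than $E_{k+1}$. Thus \eqref{Hk} holds for $k+1$, with an interval whose length is multiplied by $1-c$.

After $O(\log\Theta)$ steps the interval is shorter than $\Theta^{-3}$. So there is a deterministic number $q_\Theta$ such that, with probability at least $1-Ce^{-\Theta/2}$,
\[|d_{t+\zeta}-q_\Theta d_t|\le\Theta^{-3}d_t+e^{C\log^2\Theta}\quad\text{for all }t\in\zeta\N\cap[\Theta,4\Theta].\]

Fix two vertices $A,B$ of $T_0$. By \eqref{tails} and Lemma \ref{trace}$(ii)$, the variables $\log(e^{-\lambda t}d_t(A,B))$ are tight. The ranges of $t$ for $\Theta$ and $2\Theta$ overlap, so $|q_\Theta-q_{2\Theta}|\le C\Theta^{-3}$. Along powers of $2$ we thus have $q_\Theta=q_\infty+O(\Theta^{-3})$. For each $k$, the ratio $d_{t+k\zeta}(A,B)/d_t(A,B)$ tends to $q_\infty^k$ in probability, and tightness forces $q_\infty=e^{\lambda\zeta}$. The Borel--Cantelli lemma ends the proof.
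\end{proof}

\subsection{Asymptotic behavior for the Gromov--Hausdorff--Prokhorov topology}

Let $V_\infty=\bigcup_tV(T_t)$, and let $1/\zeta$ be an integer. The errors in Proposition \ref{rate}, multiplied by $e^{-\lambda t}$, are summable. Hence $e^{-\lambda t}d_t$ converges almost surely along $\zeta\N$ to a pseudo-metric $D$ on $V_\infty$. This limit does not depend on $\zeta$, since $\N\subset\zeta\N$. For large $t\in\zeta\N$,
\begin{equation}\label{approx}
|D-e^{-\lambda t}d_t|\le Ct^{-2}e^{-\lambda t}d_t+e^{-\lambda t+C\log^2t}\quad\text{on }V(T_t)\times V(T_t).
\end{equation}

A path between two disjoint closed simplices of $T_s$ uses an element of $T_s$. By \eqref{tails} and Fatou's lemma, almost surely
\begin{equation}\label{sep}
\text{disjoint closed simplices of $T_s$ have their vertices in $V_\infty$ at positive $D$-distance,}
\end{equation}
the distance being taken between the two sets. In particular $D$ is a metric. Let $(S,D)$ be the completion of $V_\infty$. For a closed simplex $\sigma$ of some $T_s$, the \emph{cell} $S_\sigma$ is the closure in $S$ of $V_\infty\cap\sigma$.

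Apply Lemma \ref{apriori}$(c)$ between consecutive integer times, then \eqref{approx}, and sum. We find that almost surely
\begin{equation}\label{mesh}
\max_{f\text{ face of }T_s}\operatorname{diam}(S_f)\le e^{-\lambda s+o(s)}.
\end{equation}
So $S$ is compact, and $V(T_t)\to S$ for the Hausdorff distance. By \eqref{approx}, $e^{-\lambda t}d_t-D$ tends uniformly to $0$ along $\zeta\N$. If $t\le t'\le t+\zeta$, then $d_t\le d_{t'}\le d_{t+\zeta}$ on $V(T_t)$, and by Lemma \ref{apriori}$(c)$ every vertex of $T_{t'}$ is within distance $Ct^2$ of $V(T_t)$. Letting $\zeta\to0$ gives the uniform convergence along all real times.

For a face $f$ of $T_s$, the number of faces of $T_t$ in $f$, multiplied by $e^{-\beta t}$, converges to a limit $\nu_f$. These masses are additive, their total is $2W$, and
\begin{equation}\label{mass}
\E(\nu_f\mid\F_s)=e^{-\beta s},\qquad\E(\nu_f^2\mid\F_s)\le Ce^{-2\beta s}.
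\end{equation}
They define a measure $\nu$ on the nested sequences $(f_s)_{s\in\N}$, where $f_s$ is a face of $T_s$. By \eqref{mesh}, such a sequence determines a point of $S$. Let $\mu$ be the image of $\nu/(2W)$. The sides of $f$ carry $O(e^t)$ vertices of $T_t$. By Euler's formula, the proportion of the vertices of $T_t$ that lie in $f$ therefore tends to $\nu_f/(2W)$. With \eqref{mesh}, this shows that the uniform measure on $V(T_t)$ tends to $\mu$.

The criterion of Section \ref{top} now applies. By \eqref{yule}, we obtain the convergence in Theorem \ref{main} with
\[\alpha=\lambda/\beta=\lambda p/3,\qquad D_S=W^{-\alpha}D.\]
The bounds on $\alpha$ come from Proposition \ref{expo}.

\section{Some features of the limit}\label{limit}

\subsection{Topology}

For $x\in\Sph$, choose nested closed faces $f_s$ of $T_s$ that contain $x$. Let $\Pi(x)$ be the common point of the cells $S_{f_s}$. The closed faces of $T_s$ that contain $x$ share a vertex, and their union is a neighborhood of $x$. By \eqref{mesh}, $\Pi$ is well defined and continuous. Its image is compact and contains $V_\infty$, so it is $S$.

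Fix $z\in S$ and $s$. Suppose that $z\in S_\sigma\cap S_{\sigma'}$ for two closed simplices of $T_s$. At any later time, each of them contains a closed simplex whose cell contains $z$. By \eqref{sep}, these two simplices share a vertex. By \eqref{mesh}, these vertices converge to $z$. Hence $z\in S_{\sigma\cap\sigma'}$.

So there is a smallest closed simplex of $T_s$ whose cell contains $z$. The closed faces whose cells contain $z$ are exactly those that contain this simplex, and their union $Q_s$ is a closed disc. The discs $Q_s$ decrease with $s$, and \eqref{mesh} gives $\Pi^{-1}(z)=\bigcap_sQ_s$. This set is connected. Its complement is an increasing union of open discs, so it is connected too. By Moore's theorem, $S$ is homeomorphic to $\Sph$.

\subsection{Hausdorff dimension}

By \eqref{yule} and \eqref{mesh}, the dimension is at most $\beta/\lambda=1/\alpha$. For the lower bound, fix $\varepsilon>0$, let $s$ be an integer, and put $k=\lceil\varepsilon s\rceil$. Call a nested sequence of faces \emph{exceptional at time $s$} in each of the following three cases.
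\begin{itemize}
\item[-] The closure of $f_{s+k}$ meets $\partial f_s$. Count the pairs made of a vertex on $\partial f_s$ and an incident face inside $f_s$. Their mean number grows at exponential rate at most $\rho+3=\beta-\rho$. So these sequences have expected $\nu$-mass at most $Ce^{-\rho k}$.
\item[-] We have $\nu_{f_s}>e^{-\beta s+k}$. By \eqref{mass}, the expected mass is at most $Ce^{-k}$.
\item[-] Some closed face of $T_{s+k}$ in $f_s$, disjoint from $\partial f_s$, has its cell at $D$-distance less than $e^{-\lambda s-C_3k}$ from $V_\infty\cap\partial f_s$. A path from this face to $\partial f_s$ uses an element of $T_{s+k}$ in the closure of $f_s$. There are at most $Ce^{\beta k}$ such elements on average. By \eqref{tails}, the event has probability at most $Ce^{-2k}$ for a given $f_s$, if $C_3$ is large. By \eqref{mass} and the Cauchy--Schwarz inequality, the expected mass is at most $Ce^{-k}$.
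\end{itemize}
Almost surely, $\nu$-almost every sequence is thus exceptional only finitely often. Let $z$ be the point coded by such a sequence. For large $s$, the open ball of center $z$ and radius $e^{-\lambda s-C_3k}$ meets no cell of a face of $T_s$ other than $f_s$. Its $\mu$-measure is therefore at most $e^{-\beta s+k}/(2W)$. By the mass distribution principle, the dimension is at least $(\beta-\varepsilon)/(\lambda+C_3\varepsilon)$. Letting $\varepsilon\to0$ ends the proof of Theorem \ref{main}.\hfill$\Box$

\section{Appendix}\label{ap}

\subsection{Proof of Lemma \ref{count}}\label{apcount}

Consider one move, from $T$ to $T^+$. A trace in $T^+$ is a \emph{lift} of a trace $\tau$ in $T$ if some path has these two traces. Every trace counted after the move is a lift of a trace counted before it. A lift differs from $\tau$ only in the closure of the one or two modified faces, so $\tau$ has at most $C$ lifts, with $C$ absolute. Their weights are at least $\kappa=\kappa(\tau)$. Call a lift \emph{light} if its weight is $\kappa$. In that case the path meets neither the new vertex nor a new edge inside a modified face, and it meets at most one half of a split edge.

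Call a face \emph{active} if it contains an end of the path, or if one of its sides is met or used. A path can enter only active faces. So if no active face is modified, the only lift is $\tau$. The moves that modify a face containing an end have total rate at most $2(\rho+3)$. The other moves that modify an active face have total rate at most $C\rho\kappa$. For these, we count the light lifts.
\begin{itemize}
\item[-] For a face move in $f$, there is none if $f$ is used. Otherwise the only possible light lift is $\tau$.
\item[-] For an edge move on $e$, there is none if $e$ is used. If $e$ is not met, the only possible light lift is $\tau$. If $e$ is met, a light lift is determined by the half of $e$ that it meets, so there are at most two. There can be two only if a face of $e$ is used, or if $e$ is the only site met. Indeed, otherwise the path joins $e$ to an end $A$ of $e$ inside the diamond, and the half must be the one adjacent to $A$.
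\end{itemize}
Let $\tau$ use $n_F$ faces and $n_E$ edges. For fixed $\theta\le1$, the contribution of $\tau$ to the drift of $\sum\theta^\kappa$ is thus at most
\begin{equation}\label{drift}
\theta^\kappa\big(C\rho\theta\kappa-(\rho-3)n_F-n_E+C\rho\big).
\end{equation}
The last term comes from ends lying in faces and from traces with a single site. It is absent if $\tau_0$ is the trace of a crossing or of a bridge, since then the ends lie on the skeleton and $n\ge1$.

For $s<1$ we have $\frac{d}{ds}\theta_s^\kappa=-C_0\rho\theta_s\kappa\,\theta_s^\kappa$, which compensates the first term of \eqref{drift} if $C_0\ge C$. For $s\ge1$ and $C_0\ge26C$, the first term is at most $(9n+4)/26$. This is at most $n/2$ when $n\ge1$, while $(\rho-3)n_F+n_E\ge n$.

Hence the drift of $\Sigma_s$ is always at most $C_0\rho\Sigma_s$. For a crossing or a bridge it is non-positive for $s<1$, and at most $-\Sigma_s/2$ for $s\ge1$. We have $\Sigma_0\le1$. Stopping at the $k$th move, and letting $k\to\infty$ by Fatou's lemma, gives the two bounds.\hfill$\Box$

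\subsection{Proof of Proposition \ref{geo}}\label{apgeo}

All lengths are taken at time $t$. We first show that a typical edge is shielded by the vertices inserted next to it, so that geodesics can enter it only through its ends.

Let $s\le t-1$ and let $e=AB$ be an edge of $T_s$. Denote its diamond by $O_e$. If $e$ survives until $s+h$, denote by $I_e$ its diamond in $T_{s+h}$. The \emph{exterior} of $e$ is the information given by $\F_{s+h}$ and by the later evolution of the zone of $e$ outside $I_e$, including the splitting of the four sides of $I_e$. Collar paths of $e$ are defined on both of its sides, as in Section \ref{order}.

We say that $e$ is \emph{sealed} if it is ripe on $[s,s+h]$ and if any two vertices of $T_t$ on $\partial O_e$ are joined, in the closed zone of $e$ and outside $I_e$, by a path shorter than every collar path of $e$. This depends only on the exterior of $e$.

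\begin{lem}\label{seal}
Given $\F_s$, the probability that $e$ survives until $s+h$ without being sealed is negligible. If $e$ is sealed, a geodesic of $T_t$ between two vertices of $T_s$ can meet $I_e$ only along a bridge of $e$ in $T_s$.
\end{lem}

\begin{proof}
Constants are absolute in this proof. Let $u=t-s-h$. By Lemma \ref{collar} and Proposition \ref{scale}$(ii)$, up to a negligible probability, all collar paths are longer than $\rho^{\eta/2}R(u)/2$. By \eqref{ripe} we may also assume that $e$ is ripe.

Put $k_j=\Lambda^2(j+1)$. Consider the sub-edges of the four sides of $O_e$ at the times $s+h+j$, for integers $0\le j\le u$. Require that each has length at most $Ck_j\Lambda R(u-j)$, and at most $k_j$ sub-edges one unit of time later. Require also that each side has at most $k_0$ sub-edges at time $s+h$. By Proposition \ref{scale}$(iii)$, this fails with probability at most $C\sum_je^{j}e^{-ck_j}$, which is negligible.

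On this event, follow nested sub-edges from a corner of $O_e$ to any vertex of $T_t$ on $\partial O_e$, using at most $k_j$ bridges at level $j$. By Proposition \ref{scale}$(i)$, the resulting length is at most
\[C\sum_jk_j^2\Lambda R(u-j)\le C\Lambda^8R(u).\]
These bridges avoid $I_e$ by Lemma \ref{indep}. Since $\Lambda^8=o(\rho^{\eta/2})$, the edge $e$ is sealed.

For the second claim, take a point of the geodesic in $I_e$. Follow the geodesic in both directions until it hits $\partial O_e$. If one of the two points obtained is neither $A$ nor $B$, this portion contains a collar path, and so it can be shortened. Hence the portion is a bridge.
\end{proof}

Set $\sigma=t-v$ and $L=(J+1)h$, and let $s_j=\sigma-L+jh$ for $0\le j\le J$. We choose the integer $J$ first, in Step 2, and then $H$ large in terms of $L$.

\medskip\noindent\emph{Step 1: usable edges.} Let $j<J$, let $e=AB$ be an edge of $T_{s_j}$, and let $X^e$ be its length. Call $e$ \emph{special} if it survives until $\sigma$, if its diamond $Q$ in $T_\sigma$ realizes $\mathcal B$, and if every bridge of $e$ in $T_{s_j}$ of length at most $\ell$ is a bridge of $e$ in $T_\sigma$. A special edge has $X^e\le\ell$. Call $e$ \emph{usable} if it is sealed and if, given its exterior, it is special with probability at least $\pi=e^{-L-H}/10$. We claim that for $H$ large,
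\begin{equation}\label{usable}
\P(e\text{ survives until }s_j+h\text{ and is not usable}\mid\F_{s_j})\le\rho^{-2\omega}.
\end{equation}

Let $\P^*$ be the law given $\F_{s_j}$ and given that $e$ survives until $\sigma+H$. Compared with survival until $s_j+h$, this conditioning does not change the law of the exterior. Let $\mathcal G$ be the intersection of the following three events.
\begin{itemize}
\item[$\mathcal G_1$:] on each side of $e$, a face move occurs in the adjacent face during $(s_j+h,\sigma)$.
\item[$\mathcal G_2$:] the same happens during $(\sigma,\sigma+h)$.
\item[$\mathcal G_3$:] every element of $T_{\sigma+h}$ in $O_e$, other than the two faces of $e$ and their five sides, has length greater than $\ell$.
\end{itemize}
After time $\sigma+h$, the elements in $\mathcal G_3$ are not affected by the conditioning. So by \eqref{tails},
\[\P^*(\mathcal G^c)\le4e^{-\rho h}+Ce^{\beta(L+1)}w_{v-h}(\ell)\le4e^{-\rho h}+Ce^{\beta(L+1)}e^{-\lambda H/2}\le\rho^{-3\omega}.\]

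On $\mathcal G$, a bridge of $e$ in $T_{s_j}$ of length at most $\ell$ can use only the seven excluded elements of $T_{\sigma+h}$. By Lemma \ref{trace}$(iii)$, all the sites that it meets lie in the closed diamond of $e$ in $T_{\sigma+h}$. By $\mathcal G_2$, this closed diamond meets $\partial Q$ only at $A$ and $B$. No face outside $Q$ has both $A$ and $B$ as corners, so the bridge stays in $Q$. Thus $e$ is special if $\mathcal G$ holds and $Q$ realizes $\mathcal B$.

On $\mathcal G_1$, the faces and the open sides of $Q$ lie in $I_e$. Given $\F_\sigma$, the evolution of $Q$ is then independent of the exterior. Hence
\[\P^*(e\text{ is special}\mid\text{exterior})\ge\tfrac14-2\,\P^*(\mathcal G^c\mid\text{exterior}).\]
By Markov's inequality, this is at least $1/10$, except with probability $20\rho^{-3\omega}$. Survival from $s_j+h$ to $\sigma+H$ has probability at least $e^{-L-H}$. With Lemma \ref{seal}, this proves \eqref{usable}.

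\medskip\noindent\emph{Step 2: a geodesic uses many usable edges.} Let $x,y\in V(T_{s_0})$ and $\mathsf d=e^{-\lambda(t-s_0)}d_t(x,y)$. We may assume that $\mathsf d\ge t^3$, since otherwise there is nothing to prove. By Lemma \ref{trace}$(iii)$ and Lemma \ref{apriori}$(a)$ and $(b)$, w.o.p.\ every geodesic $\gamma$ from $x$ to $y$ satisfies
\begin{equation}\label{two}
c_4\,\mathsf d\le\kappa_{s_0}(\gamma)\le\kappa_{s_J}(\gamma)\le C_4e^{Jh}\,\mathsf d,
\end{equation}
where $c_4$ and $C_4$ do not depend on $J$ or $H$. Choose $J$ such that $Jh\ge1$ and $e^{Jh}>C_4/c_4$. For each such $\gamma$ there is then a $j<J$ with $\kappa_{s_{j+1}}(\gamma)\le e^{2h}\kappa_{s_j}(\gamma)$. With $n=n_{s_j}(\gamma)$, this gives
\[\Delta=\kappa_{s_{j+1}}(\gamma)-\kappa_{s_j}(\gamma)\le39hn.\]

Call bad the faces of $T_{s_j}$ that are not filled at time $s_{j+1}$, and the edges that survive until $s_{j+1}$ without being usable. By \eqref{fill}, \eqref{usable} and (B) with $n_0=t^2$, w.o.p.\ $\gamma$ uses at most $n/10$ bad elements. By Lemma \ref{trace}$(iv)$, it therefore uses at least $n-4\Delta-n/10\ge n/2$ usable edges. So, for some $j<J$ and some color, $\gamma$ uses at least $c_5\mathsf d$ usable edges of $T_{s_j}$ of this color, where $c_5=c_4/(26\chi)$.

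Call an edge of $T_{s_j}$ \emph{low} if $X^e\le\ell$. By \eqref{tails}, this has conditional probability at most $Ce^{-\lambda H/2}$. Apply Lemma \ref{peierls} with $n_0=t^2$ and $\varepsilon=c_5e^{-Jh}/(4C_4)$, taking $H$ so large that $q\le1/2$. By \eqref{two}, w.o.p.\ every geodesic from $x$ to $y$ uses at most $c_5\mathsf d/2$ low edges at each level $s_j$.

\medskip\noindent\emph{Step 3: many usable edges are special.} Fix $j<J$ and a color. Let $\mathcal U$ be the set of usable edges of $T_{s_j}$ of this color. Condition on $\F_{s_j+h}$ and on the whole later evolution outside the diamonds $I_e$, $e\in\mathcal U$. The evolutions in these diamonds are then independent. Each determines $X^e$ and whether $e$ is special, and $e$ is special with probability at least $\pi$.

Let $\Gamma$ be the graph obtained from $T_t$ by removing what lies in $I_e$, for each $e\in\mathcal U$, and adding an edge $\hat e$ of length $X^e$ between the ends of $e$. Under our conditioning, only the lengths $X^e$ are random. By Lemma \ref{seal}, a geodesic of $T_t$ from $x$ to $y$ becomes a shortest path of $\Gamma$ when its bridges of edges $e\in\mathcal U$ are replaced by the edges $\hat e$. Conversely, a shortest path of $\Gamma$ becomes a geodesic of $T_t$ when each $\hat e$ is replaced by a shortest bridge.

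Order the self-avoiding paths of $\Gamma$ from $x$ to $y$ so that those with more edges $\hat e$ come first. Let $\gamma^*$ be the first shortest path. Let $U$ be the set of $e\in\mathcal U$ such that $\hat e\in\gamma^*$ and $e$ is either special or not low. Let $N$ be the number of special edges in $U$. We claim that
\begin{equation}\label{harris}
\P\big(|U|\ge k,\ N<\pi|U|/2\big)\le e^{-\pi k/8}\quad\text{for all }k.
\end{equation}

Fix a path $\gamma$ of $\Gamma$, and define $U(\gamma)$ and $N(\gamma)$ in the same way. Condition further on $U(\gamma)$ and on the lengths $X^e$ for $e\notin U(\gamma)$. The remaining lengths are independent. An edge of $U(\gamma)$ is special exactly when $X^e\le\ell$, and this has probability at least $\pi$. The event $\{\gamma^*=\gamma\}$ is decreasing in these lengths, since shortening an edge of $\gamma$ shortens no other path by more. The event $\{N(\gamma)<\pi|U(\gamma)|/2\}$ is increasing, and by Chernoff's bound its probability is at most $e^{-\pi|U(\gamma)|/8}$. By Harris's inequality for independent variables, the two events are negatively correlated. Summing over $\gamma$ gives \eqref{harris}.

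Apply \eqref{harris} with $k=c_5t^3/2$ to all pairs $x,y$, all $j<J$ and all colors. The expected number of pairs is at most $Ce^{2\beta t}$, so w.o.p.\ none of these events occurs. Given $x$ and $y$, take the level and the color provided by Step 2. By the choice of the order, $\gamma^*$ contains at least $c_5\mathsf d$ edges $\hat e$. At most $c_5\mathsf d/2$ of them are low. Hence $|U|\ge c_5\mathsf d/2$ and $N\ge\pi c_5\mathsf d/4$. A shortest bridge of a special edge is a bridge in $T_\sigma$. So the geodesic of $T_t$ obtained from $\gamma^*$ has the required property.\hfill$\Box$

\end{document}
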